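\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Proposition}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\CCC{\mathcal C}
\def\RRR{\mathcal R}
\def\KKK{\mathcal K}
\def\sm{\setminus}
\def\ep{\varepsilon}
\def\tl{\tilde}

\begin{document}
\begin{center}{\large A priori bounds and combinatorial rigidity\\ of multicritical polynomials of bounded type}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove complex a priori bounds for infinitely renormalizable polynomials of bounded type. The degree and the number of critical points are arbitrary, and primitive and satellite renormalizations may occur in any order. We deduce that these polynomials are combinatorially rigid. The proof combines the covering lemma of Kahn and Lyubich with an estimate for rectangles that cross many preimages of little Julia sets.
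\end{abstract}

\section{Introduction}
Much of holomorphic dynamics rests on the expectation that the combinatorics of the critical orbits determines the geometry. Peng and Tan \cite{PT}, following Lyubich \cite{L}, work towards the following goal.

\medskip
\noindent{\bf Rigidity problem.} Show that combinatorially equivalent maps are quasi-conformally conjugate and that, Latt\`es maps aside, the Julia set supports no quasi-conformal deformation.
\medskip

For finitely renormalizable polynomials without indifferent cycles this was done by Yoccoz \cite{Hu} in degree two, by Avila, Kahn, Lyubich and Shen \cite{AKLS} for one critical point, and by Kozlovski and van Strien \cite{KvS} in general. Peng and Tan \cite{PT} treat multicritical maps with disconnected filled Julia set. Their theorem needs a hypothesis at the periodic components that contain critical points, and so leads back to polynomials with connected Julia set. The main remaining case is infinite renormalization. There one needs \emph{a priori bounds}: a lower bound for the moduli of the renormalizations. Such bounds are known in the following cases (see also the survey \cite{D}).

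\smallskip\noindent
(i) Real polynomials with real critical points \cite{Su,Sm,KSS}.\\
(ii) Complex quadratic polynomials of high type \cite{L}, of bounded primitive type \cite{K}, and of several further primitive types \cite{KL2}.\\
(iii) Complex quadratic polynomials of bounded type, satellite renormalizations included (Dudko and Lyubich \cite{DL}).
\smallskip

Some restriction is necessary. Satellite renormalizations with rapidly growing periods have no a priori bounds \cite{So}, and the rational lamination need not determine an infinitely renormalizable cubic polynomial \cite{He}.

Here we prove a priori bounds and rigidity for bounded type in every degree, with any number of interacting critical points. To our knowledge no such result was available for complex multicritical polynomials, nor for non-real satellite combinatorics in degree greater than two. Unbounded combinatorics is not treated.

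We work in the near-degenerate regime of Kahn \cite{K}. From there come the pullback of wide rectangles and of arcs to the outer boundary, and the use of the covering lemma \cite{KL1}. From Dudko and Lyubich \cite{DL} we take the idea of playing an exponential upper bound for the degeneration against faster forced growth. Those papers align the wide rectangles with a quadratic Hubbard tree, and \cite{DL} also needs an analysis of waves. Both steps are replaced here by Proposition \ref{rect}, which says that a rectangle is narrow if its leaves meet many preimages of little Julia sets. Its proof does not depend on the position of the critical points. The passage from bounds to rigidity follows Sullivan \cite{Su}.

Section 2 gives the definitions and Theorems \ref{bounds} and \ref{rigid}. Section 3 reduces Theorem \ref{bounds} to a Main Proposition, and section 4 proves Theorem \ref{rigid}. The Main Proposition occupies section 5: it is reduced to Proposition \ref{rect} in subsection 5.2, and that proposition is proved in subsection 5.3. The appendix applies the bounds to the Multibrot sets.

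\section{Statement}
Let $f$ be a polynomial of degree at least two with connected filled Julia set $K_f$. Let $P$ be the closure of the forward orbits of its critical values.

\begin{center}\fbox{\parbox{0.93\textwidth}{
{\bf The set-up.} A \emph{tower} for $f$ consists of integers $1=p_0<p_1<\cdots$, each dividing the next, and continua $K^n_a$, $a\in\Z/p_n\Z$, with $K^0_0=K_f$, such that:

(T1) $f(K^n_a)=K^n_{a+1}$, $K^{n+1}_a\subset K^n_a$, and $K^n_a$ is the filled Julia set of a polynomial-like restriction of $f^{p_n}$ of degree at least two;

(T2) for $n\ge1$ there is a finite set $\RRR_n$ of external rays, permuted by $f$ and fixed by $f^{p_n}$, such that the sets $K^n_a$ lie in the closures of distinct components of the complement of the closed rays.}}
\end{center}

The $K^n_a$ are the \emph{little Julia sets of level $n$}. Condition (T2) lets them touch but not cross. It holds for renormalizations obtained by tuning, by the separation theorem of \cite{GM}. The tower is \emph{bounded by $B$} if $p_{n+1}/p_n\le B$ for all $n$. Its \emph{solenoid} is $\Sigma=\bigcap_n\bigcup_aK^n_a$.

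Let $\CCC=\CCC(D,B)$ be the class of monic centered polynomials equipped with a tower bounded by $B$, such that all critical values lie in $\Sigma$ and the maps in (T1), including $f$, have degree at most $D$.

\begin{theorem}\label{bounds}
(a) There is $\mu=\mu(D,B)>0$ with the following property. For $f\in\CCC$ and all $n\ge1$ and $a$, the map $f^{p_n}$ has a polynomial-like restriction $U'\to U$ with filled Julia set $K^n_a$ such that
$$\operatorname{mod}(U\sm\overline{U'})\ge\mu,\qquad U\cap P\subset K^n_a .$$

(b) For every bounded tower of every polynomial with connected Julia set, the restrictions in (T1) can be chosen with moduli bounded away from zero, and $\max_a\operatorname{diam}K^n_a\to0$.
\end{theorem}

A polynomial is \emph{of bounded type} if it has finitely many bounded towers such that every critical orbit enters one of their solenoids. By Theorem \ref{bounds}(b), each solenoid is then a minimal Cantor set. So we may take the solenoids disjoint, and $P$ is their union together with a finite set. For large $n$, a thin Jordan neighborhood of $K^n_a$ meets $P$ only in $K^n_a$ (see Lemma \ref{sep}). Let $\gamma^n_a$ be the homotopy class of its boundary in $\C\sm P$.

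Two polynomials $f,\tl f$ of bounded type are \emph{c-equivalent} if there are orientation preserving homeomorphisms $h_0,h_1$ of $\C$ such that
$$\left\{\begin{array}{l}
h_0(P)=\tl P,\quad h_1\text{ is isotopic to }h_0\text{ rel }P,\quad h_0\circ f=\tl f\circ h_1;\\
\text{the towers can be paired, with equal periods, so that }h_0(\gamma^n_a)=\tl\gamma^n_a\text{ for large }n.
\end{array}\right.$$
The first line is the combinatorial equivalence of \cite{Mc2,PT}. The second says that it matches the renormalizations.

\begin{theorem}\label{rigid}
Two c-equivalent polynomials of bounded type are affinely conjugate. A polynomial of bounded type has no invariant line field on its Julia set.
\end{theorem}

\begin{corollary}\label{top}
If a polynomial is conjugate to a polynomial of bounded type by an orientation preserving homeomorphism, then the two are affinely conjugate.
\end{corollary}

\section{Proof of Theorem \ref{bounds}}
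Any two little Julia sets of level $n$ are separated by two rays of $\RRR_n$ with a common landing point, and they can meet only at that point. A component of $\bigcup_aK^n_a$ is called a \emph{flower} of level $n$.

\begin{lemma}\label{sep}
No little Julia set of level $n+1$ contains the landing point of a ray of $\RRR_n$. Hence $K^{n+1}_b\cap K^n_a=\emptyset$ unless $b\equiv a \pmod{p_n}$.
\end{lemma}
\begin{proof}
Suppose such a point $x$ lies in $K^{n+1}_b$. It is fixed by $f^{p_n}$, so it also lies in $K^{n+1}_{b+p_n}$. The two rays separating these sets therefore land at $x$. All periodic rays landing at $x$ have the same period, so these two are fixed by $f^{p_n}$. Thus $f^{p_n}$ preserves each of their sides near $x$. But it maps the points of $K^{n+1}_b\sm\{x\}$ near $x$ to the other side.
\end{proof}

So a flower of level $n$ lies in one little Julia set of level $n-1$, and has at most $B$ members. The flowers are permuted by $f$, and they are full by (T2).

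\begin{lemma}\label{induce}
Let an orientation preserving homeomorphism $\chi$ conjugate $f^{p_k}$ near $K^k_a$ to a polynomial $g$ near $K_g$. Then the images of the little Julia sets contained in $K^k_a$ form a tower for $g$.
\end{lemma}
\begin{proof}
Only (T2) needs checking. The end of a ray of $\RRR_n$ landing on $K^k_a$ is sent to an access to $K_g$. By Lindel\"of's theorem this access contains an external ray of $g$, and the correspondence respects the dynamics. The way in which two accesses to a point divide $K_g$ depends only on the accesses.
\end{proof}

We now fix notation. The \emph{width} of a curve family is the reciprocal of its extremal length. It is subadditive. It does not increase under holomorphic maps, and it increases by at most the degree under pullback. A \emph{disc} is a bounded simply connected domain. For a full continuum $K$ in a disc $V$ we put $w(K,V)=1/\operatorname{mod}(V\sm K)$. We call $V$ a \emph{collar} of $K$, of width $w(K,V)$, if $V\cap P\subset K$.

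Let $V$ be a collar of $K$, let $K'$ be a component of $f^{-j}(K)$, and let $V'$ be the component of $f^{-j}(V)$ containing it. Then $V'\sm f^{-j}(K)$ is a connected unbranched cover of the annulus $V\sm K$. Hence $V'$ is a collar of $K'$, and
\begin{equation}\label{pull}
V'\cap f^{-j}(K)=K',\qquad w(K',V')=\deg(f^j|_{K'})\,w(K,V).
\end{equation}

Until the last paragraph of this section, $f\in\CCC$. Thus $P\subset\Sigma$.

\begin{lemma}\label{funnel}
Let $K=K^n_a$ and $F=f^{p_n}$. Let $T$ be a compact set disjoint from $K$, with $F(T)\subset T$ and $P\subset K\cup T$. Suppose that $K$ has a collar of width at most $A$ disjoint from $T$.

(a) $K$ has a Jordan collar $V$ of width at most $2A$ which is disjoint from $T$ and contains its own pullback by $F$.

(b) $F$ has a polynomial-like restriction $U'\to U\subset V$ around $K$, and it has a straightening $\chi$ which maps $U$ onto the region inside the equipotential of level $1$ of a polynomial in $\CCC$. The numbers $1/\operatorname{mod}(U\sm\overline{U'})$ and $w(K,U)$ and the dilatation of $\chi$ are bounded in terms of $A$ and $D$.
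\end{lemma}
\begin{proof}
(a) Let $S$ be the component of $\C\sm(K\cup T)$ adjacent to $K$. Its annular cover corresponding to $K$ has modulus at least $1/A$. Let $u$ be the harmonic function on this cover equal to $1$ on the side of $K$ and $0$ on the other side. For $t\ge1/2$ the set $\{u>t\}$ embeds in $S$, since it lies in the funnel. Let $V_t$ be its union with $K$, and put $V=V_{1/2}$.

The component $S'$ of $F^{-1}(S)$ adjacent to $K$ lies in $S$. The inclusion lifts to a map $\iota$ of annular covers, and $u\circ\iota\ge u\circ F$ by the maximum principle. So every $V_t$ contains its pullback.

(b) This is standard; compare \cite[\S2]{K}. Choose $t$ with $w(K,V_t)=2A$. Uniformize $V_t\sm K$ and reflect in the inner circle. Then $F$ becomes a covering, of degree between $2$ and $D$, of a fixed symmetric annulus by a symmetric subannulus. These coverings form a compact family, and each strictly expands the hyperbolic metric of the fixed annulus. So a round subannulus of definite modulus contains its preimage with a definite margin. This gives $U'\to U$ with a fundamental annulus of bounded geometry, hence a straightening with bounded dilatation \cite{DH1}.

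The critical values of $F|_{U'}$ lie in $P\subset\Sigma$. By Lemma \ref{induce} the straightened polynomial is in $\CCC$.
\end{proof}

\begin{lemma}\label{limit}
Let $f_i\in\CCC$ and $l\ge1$. Along a subsequence, $f_i$ converges to a polynomial $f_\infty$, the closed rays of $\RRR_l$ converge to closed rays of $f_\infty$ with the same angles and landing pattern, and the little Julia sets of level $l+1$ have Hausdorff limits that avoid these closed rays.
\end{lemma}
\begin{proof}
By a diagonal argument we may assume that $f_i\to f_\infty$ and that, at each level, the periods, the angles and the positions of the little Julia sets and critical values are eventually independent of $i$. A periodic ray of $f_\infty$ lands at a repelling or parabolic point. In the repelling case the closed ray moves continuously with the polynomial \cite{GM}.

We claim that $f_\infty$ has no parabolic cycle. First consider two rays separating little Julia sets of level $k+1$ that lie in the same $K^k_a$. Their landing point belongs to $K^k_a$. If its period is $r$, it also belongs to $K^k_{a+r}$, so $p_{k-1}$ divides $r$ by Lemma \ref{sep}. Hence for $k\ge k_0$, say, these rays land at repelling points of $f_\infty$.

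Suppose that a critical value $v=\lim v_i$ lies in a periodic parabolic component of period $r$. Put $t=rp_{k_0}$, and take $k\ge k_0$ such that $p_k$ divides $t$ but $p_{k+1}$ does not. Then $v_i$ and $f_i^t(v_i)$ are separated by a pair of rays as above. The limit pair separates $v$ from $f_\infty^t(v)$, although both lie in one Fatou component. This proves the claim, and so all the rays converge.

Finally, suppose that points of $K^{l+1}_b(f_i)$ converge to the landing point $x$ of a limit ray of $\RRR_l$. Then $x$ also lies in the limit of $K^{l+1}_{b+p_l}(f_i)$. So the rays separating these two sets land at $x$, and for large $i$ they land at its continuation. The map $f_i^{p_l}$ preserves their two sides in a neighborhood of $x$ independent of $i$. This is impossible, as in Lemma \ref{sep}.
\end{proof}

We measure the degeneration as follows. For $n\ge1$ put
$$T^n_a=\bigcup_{b\not\equiv a\ (p_{n-1})}K^n_b\ \cup\bigcup_{b\not\equiv a\ (p_n)}K^{n+2}_b .$$
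This set is disjoint from $K^n_a$ and contains $P\sm K^n_a$, and $f(T^n_a)\subset T^n_{a+1}$. Let $W^n_a$ be the infimum of the widths of the collars of $K^n_a$ disjoint from $T^n_a$. Set
$$W_n=\max_aW^n_a,\qquad M_n=\max_{1\le k\le n}W_k .$$
Pulling collars back along the cycle shows that $W_n\le D\,W^n_a$ for every $a$.

\begin{lemma}\label{exp}
There is $A=A(D,B)>1$ such that $W_n\le A^n$ for all $f\in\CCC$ and $n\ge1$.
\end{lemma}
\begin{proof}
Let $T$ be the union of the little Julia sets of level $2$ outside $K^1_0$. Then $K^1_0$ has a collar disjoint from $T$ whose width is bounded uniformly over $\CCC$. Otherwise apply Lemma \ref{limit}, with $l=1$, to a sequence of counterexamples. The limit of $K^1_0$ lies in the closure of one complementary component of the limit rays, and the limit of $T$ lies in other open components. So one Jordan domain serves for all large $i$, a contradiction. In particular $W_1$ is bounded.

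Take $U,\chi$ and the straightened polynomial $g\in\CCC$ from Lemma \ref{funnel}(b). For $n\ge2$, the set $T^n_0\cap U$ lies in $K^1_0$, and $\chi$ maps it into the set $T^{n-1}_0$ of $g$. Intersect a collar for $g$ with $\chi(U)$ and pull it back by $\chi$. This gives $W^n_0(f)\le C\,W_{n-1}(g)+C$ with $C=C(D,B)$. The lemma follows by induction on $n$.
\end{proof}

\begin{main}
For every $\ep>0$ there are $n_0$ and $C$, depending only on $\ep,D,B$, such that for all $f\in\CCC$ and $n\ge n_0$,
$$W_n\le\ep M_{n+2}+C .$$
\end{main}

This will be proved in section 5. We first draw the consequences.

\begin{proof}[Proof of Theorem \ref{bounds}]
Take $\ep=1/(2A^2)$. By Lemma \ref{exp} the levels below $n_0$ are bounded. So $M_n\le\ep M_{n+2}+C'$ for all $n$, with $C'=C'(D,B)$. Iterating,
$$M_n\le\ep^iA^{n+2i}+2C'\longrightarrow2C'\qquad(i\to\infty).$$
Lemma \ref{funnel} now gives (a).

We next show that the little Julia sets shrink when $f\in\CCC$. The classes $\gamma^n_a$ are defined for all $n\ge1$. They are distinct and have disjoint representatives, since by Lemma \ref{sep} each can be drawn in the complementary component of $\RRR_n$ that contains $P\cap K^n_a$. By (a) their geodesics in the unbounded component of $\C\sm P$ have bounded length, and hence disjoint annular neighborhoods of definite modulus. So $\operatorname{diam}(P\cap K^n_a)\to0$ uniformly. An annulus of definite modulus separates $K^n_a$ from the other points of $P\cap K^{n-1}_a$. Therefore $\operatorname{diam}K^n_a\to0$ too.

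For (b), choose $k$ such that every critical point lying in a little Julia set of level $k$ lies in $\Sigma$. The maps in (T1) have degree at most $2^{\deg f}$, since a critical point lies in at most one little Julia set of each level. By Lemma \ref{induce}, the straightening of $f^{p_k}$ around each $K^k_a$ belongs to $\CCC(2^{\deg f},B)$. The conclusions transfer by the quasi-conformal conjugacies.
\end{proof}

\section{Proof of Theorem \ref{rigid}}
Let $f,\tl f$ be c-equivalent. Put $X=\C\sm P$ and $\tl X=\C\sm\tl P$, with their hyperbolic metrics. For each tower and each large $n$, let $Y^n_a$ be the part of $X$ between the geodesic $\gamma^n_a$ and the geodesics of level $n+2$ inside it.

We speak of the \emph{uniform case} if $f,\tl f\in\CCC$ and $h_0$ matches the curves of all levels $n\ge1$. Then we use all $n\ge0$, with $Y^0_0$ the part of $X$ outside the geodesics of level $2$.

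\begin{lemma}\label{fill}
There is $L$ such that each $Y^n_a$ is filled by at most $L$ simple closed curves which have length at most $L$ in $X$, and whose images under $h_0$ are homotopic to curves of length at most $L$ in $\tl X$. In the uniform case $L$ depends only on $D$ and $B$.
\end{lemma}
\begin{proof}
Take a sequence of counterexamples, and straighten the corresponding renormalizations. By Theorem \ref{bounds} and Lemma \ref{funnel} we obtain polynomials $F_i,\tl F_i\in\CCC$. The straightenings have bounded dilatation and are defined on collars. Apply Lemma \ref{limit}, with $l=2$, to both sequences.

In each complementary component of the limit rays that contains a limit little Julia set of level $2$, choose a Jordan disc $\Delta_b$. We require that it lies inside the equipotential of level $1$ and contains the limits of the little Julia sets of level $3$ in that component. For large $i$, the curve $\partial\Delta_b$ represents $\gamma^2_b$ for $F_i$.

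Mark a postcritical point $x_b$ of $F_i$ in each $\Delta_b$. On each component of $F_i^{-1}(\Delta_b)$, replace $F_i$ by a topological power map with the same boundary values and with center mapped to $x_b$. If the component contains $x_{b-1}$, use that point as the center. The result is a postcritically finite topological polynomial $\Theta$. Its finite postcritical set is one cycle, of length at least four, containing a critical point. Since $F_i$ converges, we may assume that $\Theta$ is independent of $i$ up to isotopy. Define $\tl\Theta$ in the same way.

The c-equivalence matches the curves of levels $n$ and $n+2$. By Alexander's trick it therefore induces a Thurston equivalence from $\Theta$ to $\tl\Theta$. By the Berstein--Levy theorem \cite{Le}, $\Theta$ is equivalent to a polynomial. By Thurston's uniqueness theorem \cite{DH2}, every self-equivalence of that polynomial is isotopic to an affine map. So there are only finitely many isotopy classes of equivalences, and we may assume that the class is independent of $i$.

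Fix a filling system of curves inside the equipotential and outside the $\Delta_b$, and fix representatives of their images. All these curves stay a definite distance from the postcritical sets. Pulled back by the straightenings, they give classes of bounded length in $X$ and $\tl X$. This is a contradiction.
\end{proof}

\begin{proposition}\label{qc}
The maps $f$ and $\tl f$ are conjugate by a quasi-conformal map that is conformal on the basin of infinity. In the uniform case its dilatation is bounded in terms of $D$ and $B$.
\end{proposition}
\begin{proof}
In both metrics, the length of a non-peripheral simple closed curve in $Y^n_a$ is comparable to its intersection number with the filling system, with constants depending on $L$. The lower bound is the collar lemma. For the upper bound, push the curve onto the system.

The geodesics $\gamma^n_a$ have bounded length. They cut $X$ into one subsurface of finite type and infinitely many spheres with at most $B+1$ holes. Complete them to a pants decomposition with bounded lengths, and choose a shortest transversal for each pants curve. Apart from finitely many curves, and without exception in the uniform case, each pants curve and its transversal are non-peripheral in some $Y^n_a$. So their lengths are bounded above and below in both metrics. The Fenchel--Nielsen coordinates of $X$ and $\tl X$ thus differ by a bounded amount, and $h_0$ is homotopic in $X$ to a quasi-conformal map $H$ \cite{ALPSS}.

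The nested annuli around the $\gamma^n_a$ show that $P$ has absolute area zero \cite[\S2.8]{Mc1}. So $H$ extends quasi-conformally to $\C$. The pullback argument (\cite[Appendix]{Mc2}, \cite[\S5]{PT}) gives the conjugacy. Its dilatation is at most that of $H$, because the correction made near infinity in that argument is pulled back to sets whose area tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
First let $f\in\CCC$. Let $Z$ be the set of monic centered polynomials conjugate to $f$ by a quasi-conformal map conformal on the basin of infinity. The uniform case of Proposition \ref{qc} applies to each of them, so $Z$ is compact.

If $f$ had an invariant line field on its Julia set, so would every $g\in Z$. The associated deformation would be a holomorphic disc in $Z$ centered at $g$. This disc is not constant, for otherwise the deforming maps would fix all repelling cycles and hence the Julia set. At a point of $Z$ where the norm of the coefficient vector is largest, this contradicts the maximum principle.

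Now let $f$ be any polynomial of bounded type. By straightening, its deep little Julia sets carry no invariant line field. Almost every orbit in the Julia set converges to $P$ \cite[Theorem 3.9]{Mc1}. It therefore eventually stays in the domains of a fixed deep renormalization, and so lands in a little Julia set. Hence the Julia set carries no invariant line field.

There are no bounded Fatou components, since all critical orbits end in solenoids and $P$ is totally disconnected. So the conjugacy of Proposition \ref{qc} is conformal.
\end{proof}

Corollary \ref{top} follows, because by Lemma \ref{induce} a topological conjugacy carries towers to towers and is a c-equivalence.

\section{Proof of Main Proposition}
In this section $f\in\CCC$. The letter $C$ denotes constants that depend on $D$, $B$ and the parameters chosen along the way, but never on $f$ or $n$. The constant $C_0$ is absolute.

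\subsection{Preliminary results}
We use two theorems of Kahn and Lyubich \cite{KL1}. They are stated there for Jordan discs, and extend to full continua by approximation.

\medskip\noindent{\bf Quasi-Additivity Law.} {\it Let $A_1,\dots,A_N$ be disjoint full continua in a disc $V$. Let $X$ be the width of the curves joining $\bigcup A_i$ to $\partial V$. Let $Z_i$ be the width of the curves joining $A_i$ to $\partial V\cup\bigcup_{j\ne i}A_j$. Then}
$$\sum_iw(A_i,V)\le\max\Big\{C(N),\ \big(2X\textstyle\sum_iZ_i\big)^{1/2}\Big\}.$$

\noindent{\bf Covering Lemma.} {\it Let $g:U\to V$ be a proper holomorphic map of degree $\Delta$ between discs. Let $E\subset E'\subset V$ be a full continuum and a disc. Let $\Lambda\subset\Lambda'$ be components of their preimages, and let $e=\deg(g|_{\Lambda'})$. Then for $0<\eta\le1$,}
$$w(\Lambda,U)\le\max\{\eta\,w(E,E'),\ C_0\eta^{-1}e^2w(E,V),\ C(\eta,\Delta)\}.$$

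A \emph{rectangle} of width $w$ is a conformal embedding of $(0,w)\times(0,1)$ with bounded image. Its \emph{leaves} are the images of the vertical segments. The width of a set of leaves is its measure in $(0,w)$.

Let $S$ be a disc minus finitely many disjoint non-degenerate full continua. Mark finitely many prime ends of $S$; they cut the ideal boundary into \emph{sides}. Let $\nu\ge3$ be the number of boundary components plus the number of marks. A \emph{proper path} in $S$ joins two sides. In a homotopy of proper paths the ends slide along the sides. A proper path is \emph{essential} if it is not homotopic into a side.

\begin{lemma}\label{thick}
(a) There are at most $6\nu$ oriented homotopy classes, called \emph{special}, such that the essential proper paths in all other classes form a family of width at most $C(\nu)$.

(b) Suppose there are no marks, and let $\Phi$ be one of the removed continua. There are at most $3\nu$ disjoint rectangles in $S$, with horizontal sides on $\partial S$ and essential leaves starting on $\Phi$, and there is a disc $V\supset\Phi$ with $V\sm\Phi\subset S$, such that $w(\Phi,V)$ is at most $C_0$ times their total width plus $C(\nu)$.
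\end{lemma}
\begin{proof}
Both parts are forms of the thick-thin decomposition; see \cite{K}. For (a), double $S$ along its sides. The result is a hyperbolic surface of area at most $4\pi\nu$. Call a class special if its double is a loop around a cusp or a geodesic shorter than the Margulis constant. All other essential paths have definite hyperbolic length.

For (b), use the complete hyperbolic metric of $S$. Outside the thin strips of the convex core, the geodesic around $\Phi$ has length at most $C(\nu)$. A strip of length $\ell$ extends through the funnels to a rectangle of width $\ell/\pi-O(1)$. Take for $V\sm\Phi$ the funnel of $\Phi$.
\end{proof}

The following notation will be used repeatedly. Given $n>s\ge2$, put $k=n-s$ and fix a little Julia set $K^k$ of level $k$. Put
$$G=f^{p_k},\qquad q=p_n/p_k\le B^s .$$
Let $\KKK$ be the union of the $q$ little Julia sets of level $n$ in $K^k$. They are permuted cyclically by $G$. By Lemma \ref{funnel}(a), $K^k$ has a collar $V$ of width at most $2M_n$ which meets no other little Julia set of level $n$, and whose pullbacks $V^j$ by $G^j$ are nested. The map $G^j:V^j\to V$ has degree at most $D^j$. We call these data a \emph{block of depth $s$}.

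\begin{lemma}\label{leak}
Given $m\ge0$ and $\ep>0$, there are $s\ge2$ and $C$ such that in every block of depth $s$, every little Julia set $K\subset\KKK$ of level $n$ satisfies
$$w(K,V^{mq})\le\ep M_n+C .$$
\end{lemma}
\begin{proof}
Choose one little Julia set of level $n$ in each little Julia set of level $n-1$ in $K^k$. This gives $N\ge2^{s-1}$ continua $A_i$. Each lies in the set $T^n_a$ of every other one. So $X\le2M_n$ and $Z_i\le3M_n$. By the Quasi-Additivity Law one of them, say $E$, has
$$w(E,V)\le4N^{-1/2}M_n+C .$$
Intersecting a collar of $E$ with $V$ gives a collar $E'\subset V$ of width at most $4M_n$.

Choose $j$ with $mq\le j<(m+1)q$ and $G^j(K)=E$. By (\ref{pull}), the pullback of $E'$ around $K$ has degree at most $D^{m+1}$. The Covering Lemma with $\eta=N^{-1/4}$ gives
$$w(K,V^{mq})\le w(K,V^j)\le4(1+C_0D^{2m+2})N^{-1/4}M_n+C .$$
Now take $s$ large.
\end{proof}

We also need two topological lemmas. Let $\Phi$ be a flower or a little Julia set. Consider a path with both ends on $\Phi$ and with interior outside $P$. Call it \emph{trivial} if it can be deformed into a collar of $\Phi$ by a homotopy in $\C\sm P$ that is fixed near the ends. This does not depend on the collar.

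A path joining two different flowers is non-trivial by convention. A simple path that encloses, together with $\Phi$, a point of $P\sm\Phi$ is non-trivial, as one sees from the winding number. An \emph{excursion} of a path from a compact set is a maximal subpath whose interior avoids the set.

\begin{lemma}\label{triv}
Let $E$ be the union of the flowers of level $n$ and $g$ an iterate of $f$. Alternatively, let $E=K^n_a$ and $g$ an iterate of $f^{p_n}$. Let $\sigma$ have its ends on $E$ and its interior outside $P$. If all excursions of $g\circ\sigma$ from $E$ are trivial, then $\sigma$ is trivial.
\end{lemma}
\begin{proof}
Let $\Phi$ be the component of $E$ where $\sigma$ starts. Let $U$ be a thin collar of $g(\Phi)$. All excursions of $g\circ\sigma$ return to $g(\Phi)$. All but finitely many lie in $U$, and the others can be deformed into $U$ in $\C\sm P$. Lifting the homotopies deforms $\sigma$ into the component $U'$ of $g^{-1}(U)$ containing $\Phi$. Since $g$ maps $(P\cup E)\sm\Phi$ outside $U$, the disc $U'$ is a collar of $\Phi$, and $\sigma$ ends on $\Phi$.
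\end{proof}

\begin{lemma}\label{link}
Let $K,K'$ be little Julia sets of any levels, both fixed by an iterate $g$. Let $g:U_1\to U$ and $g:U_1'\to U'$ be polynomial-like restrictions around them. Let $\tau$ be a compact path in $\C\sm(P\cup K)$ from $U$ to $U'$. Suppose that a lift of $\tau$ runs from $U_1$ to $U'_1$ and is homotopic to $\tau$ in $\C\sm P$, with the ends moving in $U$ and $U'$. Then $K\cap K'\ne\emptyset$, and $\tau$ is homotopic in the same sense to arbitrarily small paths near $K\cap K'$.
\end{lemma}
\begin{proof}
Lift the homotopy repeatedly. This gives lifts $\tau_i$ of $\tau$ under $g^i$, all homotopic to $\tau$. Their ends lie in the $i$-th pullbacks of $U$ and $U'$, which shrink to $K$ and $K'$. We may take $\tau$ smooth. The set $P\cup K$ is forward invariant under $g$ and contains its critical values. So the $\tau_i$ have bounded hyperbolic length in its complement, hence also in $\C\sm K$. As their initial points tend to $K$, their diameters tend to zero.
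\end{proof}

When we apply this lemma to paths that end on little Julia sets, we first remove short end segments.

\subsection{Reduction of Main Proposition}
A \emph{copy} of level $n$ is a component of some $f^{-j}(K^n_b)$. Its \emph{generation} is the least $j$ for which $f^j$ maps it onto a little Julia set of level $n$. It is \emph{strict} if its generation is positive.

\begin{proposition}\label{rect}
There is $C_1=C_1(D,B)$ with the following property. Given $N\ge2(B+1)$, $m\ge1$ and $\ep>0$, there are $n_0$ and $C$ such that the following holds for $n\ge n_0$. Let $R$ be a rectangle each of whose horizontal sides accumulates only on one flower of level $n$. Suppose that all leaves outside a set of measure $\mu$ meet at least $N$ strict copies of level $n$ and generation at most $mp_n$. Then
$$\operatorname{width}(R)\le C_1(N^{-1}+\ep)M_n+3\mu+C .$$
\end{proposition}

We postpone its proof to subsection 5.3. It will be applied twice: first to separate the flowers from one another, and then to separate the members of one flower.

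\begin{lemma}\label{flower}
For every $\delta>0$ there are $n_0$ and $C$ such that, for $n\ge n_0$, each flower $\Phi$ of level $n$ has a collar of width at most $\delta M_n+C$ that meets no other flower of level $n$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Fix $\delta'>0$. Let $R$ be a rectangle that avoids the flowers, has its horizontal sides on flowers, and has non-trivial leaves starting on $\Phi$. We show that for large $n$ its width is at most $\delta'M_n+C$.

Choose $N$ and $\ep$ with $C_1(N^{-1}+\ep)+3B\ep\le\delta'$, and put $m=7(B+2)N$. Take the block containing $\Phi$ given by Lemma \ref{leak} for $m$ and $\ep$. Put $S=V\sm\KKK$; this domain is disjoint from $P$.

Mark the prime ends of $S$ given by the rays of $\RRR_n$ that land at points where two little Julia sets touch. At such a point there is one mark for each little Julia set through it. So $\nu\le(B+2)q$. By (T2), each side on $\KKK$ accumulates on only one little Julia set. Hence homotopic proper paths start on the same little Julia set $K$ and end on the same $K'$. They are also homotopic in the sense of Lemma \ref{link}, for arbitrarily thin $U$ and $U'$.

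Discard the following leaves $\sigma$.
\begin{itemize}
\item Those that do not land, or for which some $G^j\circ\sigma$, $j\le mq$, passes through a touching point. They have measure zero.
\item Those that leave $V^{mq}$. They have measure at most $B\ep M_n+C$.
\item Those with a subpath that some $G^j$, $j\le mq$, maps to an essential non-special proper path of $S$. By Lemma \ref{thick}(a) and the bound $D^{mq}$ on the degrees, they have measure at most $C$.
\end{itemize}
By Proposition \ref{rect}, it suffices to show that every remaining leaf $\sigma$ meets at least $N$ strict copies of generation at most $mp_n$.

Suppose it does not. The set of copies that $\sigma$ meets and that $G^j$ maps into $\KKK$ increases with $j$, and changes fewer than $N$ times for $0\le j\le mq$. So it is constant on an interval $J$ of more than $6\nu$ integers. Let $j_0=\min J$. By Lemma \ref{triv}, there is a subpath $\tau$ of $\sigma$ such that $G^{j_0}\circ\tau$ is a non-trivial excursion from $\KKK$.

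No new copy is met during $J$. So $\tau_j=G^j\circ\tau$ is a proper path in $S$ for every $j\in J$. It is non-trivial by Lemma \ref{triv}, hence essential, hence special. Thus $\tau_j$ and $\tau_{j'}$ are homotopic for some $j<j'$ in $J$, and $\tau_j$ is a lift of $\tau_{j'}$ under $G^{j'-j}$. By Lemma \ref{link}, $\tau_{j'}$ has both ends on one flower and is trivial. This is a contradiction.

\emph{Step 2.} Apply Lemma \ref{leak} with $m=0$ and a small $\ep$ to get another block containing $\Phi$, with data $V$ and $\KKK$. Apply Lemma \ref{thick}(b) to $V\sm\KKK$, without marks. The rectangles that end on $\partial V$ have total width at most $B\ep M_n+C$. The others have non-trivial leaves, and their number is bounded in terms of $\ep$, $D$ and $B$. By Step 1 each has width at most $\delta'M_n+C$. Choose first $\ep$ and then $\delta'$ small enough.
\end{proof}

\begin{proof}[Proof of Main Proposition]
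Write $K=K^n_a$, $F=f^{p_n}$ and $M=M_{n+2}$. Let $\Phi$ be the flower containing $K$. We shall choose a large $N$, then $m$, and then a small $\delta$.

By Lemma \ref{flower}, $\Phi$ has a collar $O$ of width at most $\delta M+C$ that meets no other flower of level $n$. If $\Phi=K$ we are done. Otherwise let $\Psi_1,\dots,\Psi_r$ be the flowers of level $n+2$ contained in $\Phi$ but not in $K$, and let $\Psi$ be their union. They are permuted by $F$, and $r\le B^3$. By Lemma \ref{sep}, each lies in a little Julia set of level $n+1$ that is disjoint from $K$. By Lemma \ref{flower}, $\Psi_i$ has a collar $E_i$ of width at most $\delta M+C$ that meets no other flower of level $n+2$.

Put $S=O\sm(K\cup\Psi)$, without marks, so that $\nu\le B^3+2$. This domain is disjoint from $P$ and from $T^n_a$. By Lemma \ref{thick}(b), it is enough to bound each essential rectangle $R$ in $S$ that starts on $K$ by an arbitrarily small multiple of $M$, plus a constant. If $R$ ends on $\partial O$, its width is at most $\delta M+C$. So assume that it ends on $K$ or on some $\Psi_i$.

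Put $m=7(B^3+2)(N+1)$. A given critical value lies in a given flower of level $n$ or $n+2$ at most $B$ times in any $p_n$ consecutive iterates. So all pullbacks of $O$ and of the $E_i$ by $F^j$, $j\le m$, have degree bounded in terms of $m,D,B$. Let $O^j$ be the pullback of $O$ that contains $\Phi$. Discard the leaves that do not land, and those which for some $j\le m$
\begin{itemize}
\item leave $O^j$; or
\item meet a component of $F^{-j}(\Psi_i)$ in $O^j$ and leave the corresponding pullback of $E_i$; or
\item have a subpath that $F^j$ maps to an essential non-special proper path of $S$.
\end{itemize}
By (\ref{pull}) and Lemma \ref{thick}(a), the discarded leaves have measure at most $C_2\delta M+C$, where $C_2$ depends only on $m,D,B$.

We claim that every remaining leaf $\sigma$ meets at least $N$ components of $F^{-m}(K)$ other than $K$. Given the claim, Proposition \ref{rect} with $\ep=1/N$ yields
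$$\operatorname{width}(R)\le(2C_1/N+3C_2\delta)M+C ,$$
which completes the proof.

Suppose the claim fails. Then there is an interval $J\subset[0,m]$ of more than $6\nu$ integers with two properties. The set of components of $F^{-j}(K)$ met by $\sigma$ is the same for all $j\in J$. And $\sigma$ meets $F^{-j}(\Psi)$ either for no $j\in J$ or for all $j\in J$. Let $j_0=\min J$.

\emph{Case 1: $\sigma$ misses $F^{-j}(\Psi)$ for $j\in J$.} Then $\sigma$ joins $K$ to itself and encloses some $\Psi_i$, so it is non-trivial. By Lemma \ref{triv} with $E=K$, there is a subpath $\tau$ whose images $F^j\circ\tau$, $j\in J$, are non-trivial proper paths in $S$ from $K$ to $K$. They are special, so two of them are homotopic. Lemma \ref{link} makes them trivial, a contradiction.

\emph{Case 2: $\sigma$ meets $F^{-j}(\Psi)$ for $j\in J$.} Take a subpath from $F^{-j_0}(K)$ to $F^{-j_0}(\Psi)$ whose interior avoids both sets. For $j\in J$, let $\tau^j$ be its initial segment up to the first point of $F^{-j}(\Psi)$. Then $e_j=F^j\circ\tau^j$ is a proper path in $S$ from $K$ to $\Psi$, so it is special. Choose $j<j'$ in $J$ with $e_j$ homotopic to $e_{j'}$. Let $\Psi_i$ be the flower on which both end, and put $g=F^{j'-j}$.

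The path $e'=F^j\circ\tau^{j'}$ is a lift of $e_{j'}$ under $g$, and it is an initial segment of $e_j$. It ends on a component $\Psi'$ of $g^{-1}(\Psi_i)$. Since $\sigma$ was not discarded, all of $e_j$ lies in the pullback of $E_i$ around $\Psi'$. This collar meets $g^{-1}(\Psi)$ only in $\Psi'$, and it contains the endpoint of $e_j$. Hence $\Psi_i\subset\Psi'$. It follows that $g$ fixes the little Julia set $K'$ of level $n+1$ containing $\Psi_i$, and that $\Psi'\subset K'$.

The part of $e_j$ after $e'$ lies in a collar of $\Psi'$. So it can be deformed in $\C\sm P$ into any neighborhood of $K'$. Thus $e_{j'}$ is homotopic to its lift $e'$ in the sense of Lemma \ref{link}. That lemma gives $K\cap K'\ne\emptyset$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{rect}}
All copies here have level $n$. The \emph{index} of a component of $f^{-j}(K^n_b)$ is $b-j$ modulo $p_n$. Distinct copies of the same index are disjoint. A point common to two distinct copies is eventually mapped to a landing point of $\RRR_n$. By Lemma \ref{sep} that landing point is not in $P$. So the orbit of a common point contains no critical point, and two distinct copies meet in a finite set.

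\begin{lemma}\label{series}
Let $N\ge B+1$. The curves that meet each of $N$ given distinct copies form a family of width at most $C_3W_n/N$, where $C_3=C_3(D,B)$.
\end{lemma}
\begin{proof}
Let $K'$ be a copy of generation $j$, with $f^j(K')=K^n_b$. The copies $K',\dots,f^{j-1}(K')$ are distinct, so each critical point lies in at most one of them. Hence $\deg(f^j|_{K'})\le2^D$. Pull back a collar of $K^n_b$ of width at most $2W_n$ that is disjoint from $T^n_b$. This gives a collar $V(K')$ of width at most $2^{D+1}W_n$.

Let $K''\ne K'$ be a copy of generation at most $j$. If its index equals that of $K'$, then $K''$ misses $V(K')$ by (\ref{pull}). If the two indices differ modulo $p_{n-1}$, then $f^j(K'')\subset T^n_b$, and again $K''$ misses $V(K')$. Among any $B+1$ copies there are two whose indices are equal or differ modulo $p_{n-1}$. So a curve meeting $B+1$ copies crosses the annulus $V(K')\sm K'$ for one of them.

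A curve meeting all $N$ copies therefore has $\lfloor N/(B+1)\rfloor$ subpaths with disjoint parameter interiors, each crossing one of the $N$ annuli. Take the maximum of the extremal metrics of these annuli, each normalized to height one. Its area is at most $2^{D+1}NW_n$, and it gives the curve length at least $N/(2B+2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rect}]
Let $\Phi$ be the flower on which the leaves start. Take the block containing $\Phi$ given by Lemma \ref{leak} for $m+1$ and $\ep$.

\emph{Step 1. Every copy is accessible.} Let $u$ be harmonic on $V\sm\KKK$, equal to $1$ on $\KKK$ and to $0$ on $\partial V$. Let $X$ be its Dirichlet energy, and put
$$O=\{u>\max(0,1-X)\}.$$
Thus $O=V$ if $X\ge1$. The curves joining $\KKK$ to $\partial O$ have width $\max(X,1)$. So for some little Julia set $K_*\subset\KKK$, the curves that join $K_*$ to $\partial O$ in $O\sm\KKK$ have width at least $1/q$.

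Put $O^j=V^j\cap G^{-j}(O)$. The components of $O$, and hence those of $O^j$, are simply connected by the minimum principle.

Let $K'$ be a copy of generation at most $mp_n$ that meets $V^{mq}$. Then $G^{mq}(K')\subset\KKK$, and $K'\subset K^k$ by (\ref{pull}). So $G^j(K')=K_*$ for some $j\le(m+1)q$. Lift the curves above from $K'$ by $G^j$. The lifts join $K'$ to $\partial O^j$, their interiors avoid $\KKK$, and their width is at least $1/q$. We call them the \emph{accesses} of $K'$. We omit those that start in the finite set $K'\cap\KKK$ when $K'$ is strict; this does not change the width.

\emph{Step 2. Good leaves.} Call a leaf \emph{good} if it satisfies the following conditions. It lands at both ends. Its closure avoids the finitely many points where distinct copies of generation at most $mp_n$ meet. It lies in $O^j$ for all $j\le(m+1)q$. And it meets at least $N$ strict copies of generation at most $mp_n$.

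If $X\ge1$, the leaves that leave some $O^j$ have measure at most $B\ep M_n+C$, by Lemma \ref{leak}. If $X<1$, they have measure at most $\sum_jD^j\le C$. So the leaves that are not good have measure
$$\mu'\le\mu+B\ep M_n+C .$$
Let $w$ be the width of $R$. If $w\le3\mu'$ we are done. Otherwise there is a good leaf $\sigma_0$ in the middle third of $R$. In particular both horizontal sides of $R$ accumulate on flowers in $\KKK$.

\emph{Step 3. A copy met by $\sigma_0$ is met by almost all leaves on one side.} Let $K'$ be a strict copy of generation at most $mp_n$ met by $\sigma_0$, and take $j$ as in Step 1. Let $L_-$ and $L_+$ be the sets of good leaves that miss $K'$ and lie to the left and to the right of $\sigma_0$. We claim that
\begin{equation}\label{side}
\min(|L_-|,|L_+|)\le2q .
\end{equation}

Take $\sigma_\pm\in L_\pm$, and let $Q$ be the part of $R$ between them. Its boundary is a connected subset of $\sigma_-\cup\sigma_+\cup\KKK\subset O^j$. The components of $O^j$ are simply connected, so $Q\subset O^j$.

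The copy $K'$ meets $Q$ and misses $\sigma_\pm$. It may touch $\KKK$ at finitely many points. At such a point $G^j$ is a local homeomorphism. So by (T2), $K'$ lies locally in a sector whose interior is connected and disjoint from $\KKK$. Therefore $K'\sm\KKK$ is contained in a connected set that avoids $\partial Q$, and so $K'\sm\KKK\subset Q$.

Every access of $K'$ thus starts in $Q$ and ends outside $Q$. It avoids $\KKK$, so it meets $\sigma_-$ or $\sigma_+$. This holds for every pair $\sigma_\pm$. Hence each access meets all leaves of $L_-$ or all leaves of $L_+$. One of these two families of accesses has width at least $1/(2q)$.

On the other hand, the curves that meet all leaves of a set $L$ have width at most $1/|L|$. Indeed, the Euclidean metric of $R$ restricted to the leaves of $L$ has area $|L|$ and gives each such curve length at least $|L|$. This proves (\ref{side}).

\emph{Step 4. Conclusion.} Apply (\ref{side}) to $N$ strict copies met by $\sigma_0$. For at least $N/2$ of them the minimum occurs on the same side of $\sigma_0$. The leaves on that side have measure at least $w/3$. Apart from a set of measure $\mu'+2qN$, they all meet every one of these copies. By Lemma \ref{series},
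$$w/3-\mu'-2qN\le2C_3M_n/N .$$
Since $q\le B^s$, this is the required inequality, with $C_1=\max(6C_3,3B)$.
\end{proof}

\appendix
\section{An application of Theorem \ref{bounds}}
Let $\mathcal M_d$ be the connectedness locus of the family $z\mapsto z^d+c$. Cheraghi \cite{Ch}, extending Lyubich \cite{L}, proved that $\mathcal M_d$ is locally connected at an infinitely renormalizable parameter under two conditions. The maps of its combinatorial class must have a priori bounds. And their straightened renormalizations must lie in finitely many truncated secondary limbs.

\begin{theorem}
For every $d\ge2$, the set $\mathcal M_d$ is locally connected at every infinitely renormalizable parameter whose successive tunings have bounded relative periods.
\end{theorem}
\begin{proof}
Every map of the combinatorial class belongs to $\CCC(d,B)$ for one $B$, so Theorem \ref{bounds}(a) gives the bounds. Only finitely many pairs of consecutive tunings occur, so the condition on the secondary limbs holds.
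\end{proof}

For $d=2$ this is the theorem of Dudko and Lyubich \cite{DL}.

\end{document}
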